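\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sn}{{\nabla\!\!\!\!/\,}}
\newcommand{\sL}{{\Delta\!\!\!\!/\,}}
\newcommand{\Lb}{\underline L}
\newcommand{\hb}{\underline h}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\jl}{\langle\lambda\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
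\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title[Hidden symmetries and a monotone energy on Kerr]{Hidden symmetries and a monotone energy for the wave equation on the Kerr spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A positive, monotone energy with a local density is constructed for the wave equation outside every rotating, subextremal Kerr black hole. It comes from a current, quadratic in finitely many derivatives of the field, whose density, horizon flux and divergence have the right sign at each point. Boundedness and integrated decay then follow from the divergence theorem alone. This extends the method of Andersson and Blue to arbitrary subextremal rotation. Whiting's transformation is replaced by an elementary convexity argument, so the results also hold on an infinite-dimensional family of rapidly rotating black holes.
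\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the wave equation $\Box\psi=0$ outside a rotating black hole has a positive energy, with a local density, which never increases and whose rate of decrease controls the local energy. We consider, on $\R\times(r_+,\infty)\times S^2$, the metrics
\begin{equation}\label{metric}
g=-\frac{\Delta}{\Sigma}(dt-a\sin^2\theta\,d\phi)^2+\frac{\Sigma}{\Delta}dr^2+\Sigma\,d\theta^2+\frac{\sin^2\theta}{\Sigma}\big(a\,dt-(r^2+a^2)d\phi\big)^2,
\end{equation}
where $\Sigma=r^2+a^2\cos^2\theta$ and $\Delta$ is a function of $r$, as in \cite{GG}.

\begin{definition}
The metric \eqref{metric} is \emph{admissible} if $a\neq0$, $r_+>0$, the function $\Delta$ is smooth on $[r_+,\infty)$, and
\begin{itemize}
\item[(H1)] $\Delta(r_+)=0<\Delta'(r_+)$, $\Delta<r^2+a^2$, and $\partial_r^j(\Delta-r^2)=O(r^{1-j})$ for all $j\ge0$;
\item[(H2)] on $(r_+,\infty)$, both $\Delta$ and $\Delta/(r-r_+)^2$ are convex, and $\sqrt\Delta$ is concave.
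\end{itemize}
\end{definition}

For Kerr with $0<|a|<M$ one has $\Delta=(r-r_+)(r-r_-)$ with $0<r_-<r_+$, and these conditions hold. They also hold for every rotating, subextremal Kerr--Newman metric, and they survive small perturbations of these $\Delta$ that are compactly supported in $(r_+,\infty)$. Large deformations are allowed too. With $\varrho=r-r_+$, one may take any $a\ne0$ and
\[
\Delta=\varrho^2+b_0\varrho+\sum_{j=1}^n\frac{b_j\varrho^2}{\varrho+d_j},\qquad b_j,d_j>0,\quad \sum_{j=0}^n b_j\le 2r_+ .
\]
Here $\sqrt\Delta/\varrho$ is a concave function of $1/\varrho$, which gives the last condition in (H2).

Andersson and Blue \cite{AB} proved boundedness and integrated decay on slowly rotating Kerr by applying the divergence theorem to currents built from the Killing fields and Carter's operator. They wanted a method made of local differential identities, with the black-hole stability problem in view, and their method later became part of the proof of nonlinear stability for small $|a|$ \cite{GKS}. They also identified obstacles to rapid rotation. The two natural Killing fields are no longer timelike on overlapping regions, the error in the energy estimate is no longer small, and their Hardy inequality appears to fail near $|a|=0.9M$.

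We show that none of these obstacles limits the method. Once sufficiently many symmetry operators are admitted, a single current proves both estimates for any subextremal rotation. No smallness, bootstrap or limit $t\to\infty$ is needed to apply it.

\subsection{Hidden symmetries and null geodesics}\label{SS:geo}
Let $T=\partial_t$, $\Phi=\partial_\phi$, $\sigma=(r^2+a^2)^{1/2}$, and let $\sn$ and $\sL$ be the gradient and Laplacian of the unit sphere. Then
\[
\Sigma\Box=\partial_r\Delta\partial_r-\frac{\cK^2}{\Delta}+\cO,\qquad
\cK=\sigma^2T+a\Phi,\qquad \cO=\sL+2aT\Phi+a^2\sin^2\theta\,T^2 .
\]
The operators $T$, $\Phi$ and the hidden symmetry $\cO$ commute with each other and with $\Sigma\Box$. We put $G=\Sigma g^{-1}$. For a covector $\eta$ with $(\eta_t,\eta_\phi)=(-\omega,m)$,
\[
G(\eta,\eta)=\Delta\eta_r^2-\frac{K^2}{\Delta}+\cO(\eta),\qquad K=\sigma^2\omega-am,
\]
where $\cO(\eta)=\eta_\theta^2+(m/\sin\theta-a\omega\sin\theta)^2$. Trapping is governed by $k^2=K^2/\Delta$, whose derivative is
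\[
(k^2)'=\frac{K\tau}{\Delta^2},\qquad \tau=2\Delta K'-\Delta'K .
\]
For given real $(\omega,m)\ne0$, call $r>r_+$ \emph{allowed} if some null covector at radius $r$ has these momenta, and \emph{forbidden} otherwise. The allowed zeros of $\tau$ are the radii of the orbiting null geodesics.

\begin{lemma}\label{L:geo}
Let $g$ be admissible and $(\omega,m)\in\R^2\setminus\{0\}$.
\begin{enumerate}
\item[(i)] At a zero of $\tau$ in $(r_+,\infty)$ one has $K\tau'>0$. There is $r_c\in[r_+,\infty]$ with $(k^2)'<0$ on $(r_+,r_c)$ and $(k^2)'>0$ on $(r_c,\infty)$. Moreover, $r_c=r_+$ exactly if $K(r_+)=0$, and $r_c=\infty$ exactly if $\omega=0$.
\item[(ii)] All radii near a zero of $K$ in $[r_+,\infty)$ are forbidden. If $\omega=0$, so are all large radii.
\item[(iii)] The allowed zeros of $\tau$, for all $(\omega,m)$ together, lie in a compact subset of $(r_+,\infty)$.
\end{enumerate}
\end{lemma}
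\begin{proof}
Since $a\ne0$, the functions $K$ and $K'=2r\omega$ have no common zero, and hence neither do $K$ and $\tau$. Concavity of $\sqrt\Delta$ means $2\Delta\Delta''\le\Delta'^2$. At a zero of $\tau$, this and $K''=K'/r$ give
\[
K\tau'=K^2\Big(\frac{\Delta'}{r}+\frac{\Delta'^2}{2\Delta}-\Delta''\Big)>0 .
\]
Every critical point of $k^2$ is therefore a strict minimum, so there is at most one. The limits of $k^2$ at $r_+$ and $\infty$ complete (i).

Put $\vartheta=m-a\omega\sin^2\theta$. Then
\begin{equation}\label{Kth}
K+a\vartheta=\Sigma\omega,\qquad \vartheta^2\le\cO(\eta).
\end{equation}
Thus $K$ and $\vartheta$ have no common zero, and $\vartheta^2\le k^2$ on null covectors. In the situations of (ii), $k^2$ tends to zero, which proves (ii). At an allowed zero of $\tau$ we have $K=4r\Delta\omega/\Delta'$, so \eqref{Kth} gives $|\Sigma\Delta'/(4r\Delta)-1|\le|a|/\sqrt\Delta$ for some $\theta$. This fails near $r_+$ and near infinity.
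\end{proof}

\subsection{Statement of results}
Fix $\chi\in C_c^\infty((r_+,\infty))$ with $0\le\chi\le1$ and $\chi=1$ near the closure of the set in lemma \ref{L:geo}(iii). We use horizon-regular coordinates $t_*=t+f_1(r)$, $\phi_*=\phi+f_2(r)$, where
\[
f_1'=\chi_0\,(\sigma^2/\Delta-1),\qquad f_2'=\chi_0\,a/\Delta .
\]
Here $0\le\chi_0\le1$ equals $1$ near $r_+$ and is supported to the left of $\operatorname{supp}\chi$, and $f_1=f_2=0$ to the right of $\operatorname{supp}\chi_0$. By (H1), the level sets of $t_*$ are spacelike on $\mathcal M=\R\times[r_+,\infty)\times S^2$. Unless stated otherwise, $\partial_r$ refers to these coordinates. Divergences and integrals are taken with respect to $dt_*\,dr\,\sin\theta\,d\theta\,d\phi_*$, so that $\dv J=\Sigma\,\nabla_\alpha(\Sigma^{-1}J^\alpha)$.

Let $\mathbb S_N=\{T^i\Phi^j\cO^l: i+j\le N,\ l\le N\}$, and let $\mathcal T=4r\Delta T-\Delta'\cK$ be the vector field corresponding to $\tau$. The model energy density and the Morawetz density are
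\begin{align*}
e_N[\psi]&=\sum_{S\in\mathbb S_N}\Big(r^2|TS\psi|^2+r^2|\partial_rS\psi|^2+|\sn S\psi|^2+|S\psi|^2\Big),\\
b_N[\psi]&=\sum_{S\in\mathbb S_N}\Big(r^{\frac12}|\partial_rS\psi|^2+r^{-\frac32}|S\psi|^2+\chi|\mathcal TS\psi|^2\\
&\hspace{9em}+(1-\chi)\big(r^{\frac12}|TS\psi|^2+r^{-1}|\sn S\psi|^2\big)\Big).
\end{align*}
Neither degenerates at the horizon. Some degeneracy at the orbiting null geodesics is unavoidable \cite{Sb}.

\begin{theorem}[Pointwise energy--Morawetz current]\label{T:main}
Let $g$ be admissible, for instance a Kerr metric with $0<|a|<M$. There are an integer $N\geq2$, constants $c,C>0$, and a real current
\[
J[\psi]=\sum_{S,S'\in\mathbb S_N}j_{SS'}(S\psi,S'\psi),
\]
where each $j_{SS'}$ is a vector-valued sesquilinear form in the values and first derivatives of its arguments, with smooth, stationary coefficients, such that for every smooth $\psi$ and at every point of $\mathcal M$,
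\begin{enumerate}
\item[(i)] $c\,e_N[\psi]\le J^{t_*}[\psi]\le C\,e_N[\psi]$;
\item[(ii)] $J^r[\psi]\le0$ if $r=r_+$;
\item[(iii)] $\displaystyle \dv J[\psi]\le-c\,b_N[\psi]+\frac Cr\,e_N[\psi]^{1/2}\sum_{S\in\mathbb S_N}|S(\Sigma\Box\psi)|$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Monotone energy and Morawetz estimate]\label{C:main}
Let $\psi$ be a smooth solution of $\Box\psi=0$ on $\mathcal M\cap\{t_*\ge0\}$ whose data vanish for large $r$. Let $E(t)=\int_{\{t_*=t\}}J^{t_*}[\psi]$. Then $E(t)$ is uniformly equivalent to $\int_{\{t_*=t\}}e_N[\psi]$, and for $0\le t_1\le t_2$,
\[
E(t_2)+c\int_{\{t_1\le t_*\le t_2\}}b_N[\psi]\ \le\ E(t_1).
\]
In addition, $|\psi|^2\le Cr^{-1}E(0)$ for $t_*\geq 0$.
\end{corollary}

\begin{remark}
On Kerr, boundedness and integrated decay are known, and without commutation, from \cite{DRS}. What is new there is theorem \ref{T:main} and the monotonicity of a local energy. For general admissible metrics the estimates themselves appear to be new. The order $N$ comes from a compactness argument. It depends on the metric, and we give no bound for it. Frequency parameters are used to find the coefficients of $J$, but no solution is ever Fourier transformed or decomposed into modes. We do not treat higher spin or time-dependent metrics. The case $a=0$ is left out for convenience; for Schwarzschild see \cite{DR1}.
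\end{remark}

\subsection{Summary of previous results}
For $|a|\ll M$, boundedness was proved by Dafermos and Rodnianski \cite{DR3} and integrated decay by Tataru and Tohaneanu \cite{TT}, in both cases with frequency-dependent multipliers. Alinhac \cite{Al} showed that classical first-order multipliers cannot give the Morawetz estimate when $a\neq0$, and \cite{AB} overcame this by raising the order. Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS} reached all $|a|<M$, using separation of variables, the fact that superradiant frequencies are not trapped, and a continuity argument. Civin \cite{Ci} treated Kerr--Newman. These works rely on the mode stability theorem of Whiting \cite{Wh} and its extension to real frequencies \cite{SR}, see also \cite{AMPW}. Whiting's theorem is also an input to the recent proofs of nonlinear stability in the full subextremal range \cite{Hi,Sz}. It has been revisited in \cite{CT,PV} by arguments which again use the particular form of the Kerr equations. For Kerr--de Sitter, see \cite{Hi2}.

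Within physical space, Stogin \cite{St} handled axisymmetric waves for all $|a|<M$. The closest work to ours is that of He and Klainerman \cite{HK1,HK2}. They extend the method of \cite{AB} to general waves for $|a|\le0.75M$, and they expect this restriction to be technical. Their proof uses a physical-space version of Whiting's transformation, and a continuity argument in $a$ which requires azimuthal decomposition of the solution. The operator $\mathcal T$ is their trapping operator, up to a factor. Classical currents adapted to ranges of $m/\omega$ are applied to frequency-localised waves in \cite{DHRT}. Our vector fields in section \ref{SS:fields} are of that kind.

\subsection{A monotonicity result for the radial equation}
At bounded frequency, the possible obstruction to theorem \ref{T:main} is a solution of
\begin{equation}\label{ode}
(\Delta\psi')'+\Big(\frac{K^2}{\Delta}-\lambda\Big)\psi=0
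\end{equation}
which only carries waves into the black hole and out to infinity. Here $r$ is the Boyer--Lindquist coordinate. In the superradiant range, such a solution would cross a potential barrier without reflection. The next lemma excludes this by a monotonicity formula of Sonin type, cf.\ \cite{Ha}. It takes the place of Whiting's transformation.

\begin{lemma}\label{L:barrier}
Let $g$ be admissible, $\omega,m\in\R$, $\omega K(r_+)<0$ and $\lambda>0$. Let $\psi$ solve \eqref{ode}, and put $P=\Delta\psi'$. Suppose that $\psi=O(1)$ and $P+iK\psi=O(\Delta)$ as $r\to r_+$, and that $\psi=O(r^{-1})$ and $P-iK\psi=O(1)$ as $r\to\infty$. Then $\psi=0$.
\end{lemma}
\begin{proof}
By conjugation we may assume $\omega>0$, so $K=\omega(r^2-r_0^2)$ with $r_0>r_+$. With $\partial_x=\Delta\partial_r$ and $R=K^2-\lambda\Delta$, the equation reads $\psi_{xx}+R\psi=0$. Where $R>0$ and $R_x\ne0$, set
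\[
q=\sqrt R,\qquad v=P-iq\psi,\qquad Q=\frac{4R}{R_x}|v|^2+2\Re(\bar\psi P).
\]
From $v_x=-iqv-iq_x\psi$ we obtain $(|v|^2)_x=-2q_x\Im(\bar\psi v)$. We also have $(\Re\bar\psi P)_x=|v|^2+2q\Im(\bar\psi v)$. Hence
\begin{equation}\label{sonin}
Q_x=\frac{2(3R_x^2-2RR_{xx})}{R_x^2}\,|v|^2 .
\end{equation}
We claim that the coefficient is nonnegative wherever $R>0$.

\step{Step 1: The inner region.} On $(r_+,r_0)$, $R$ decreases and has one zero $r_1$. The claim says that
\[
-R_xR^{-3/2}=\Delta\,(2|K|K'+\lambda\Delta')\,R^{-3/2}
\]
increases on $(r_+,r_1)$. This holds because $\Delta$, $K'$, $\Delta'$, $R^{-3/2}$ and $|K|R^{-3/2}=K^{-2}(1-\lambda\Delta/K^2)^{-3/2}$ are positive and nondecreasing.

\step{Step 2: The outer region.} For $r>r_0$ put
\[
d=r-r_0,\quad \nu=\frac{dK'}{K}=\frac{2r}{r+r_0},\quad \beta=\frac{d\Delta'}{2\Delta},\quad \gamma=\frac{d^2\Delta''}{2\Delta},\quad y=\frac{\lambda\Delta}{K^2}.
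\]
Concavity of $\sqrt\Delta$ gives $(r-r_+)\Delta'\le2\Delta$, so $0<\beta\le1<\nu$. Thus $y$ decreases from $\infty$ to $0$, and $R$ has one zero $r_2>r_0$.

We also have $\gamma\ge4\beta-3$. Indeed, for fixed $r$, the polynomial $\delta^2\Delta''-4\delta\Delta'+6\Delta$ is nonnegative at $\delta=r-r_+$, by convexity of $\Delta/(r-r_+)^2$. It decreases on $0\le\delta\le r-r_+$, since there $\delta\Delta''\le\delta\Delta'^2/(2\Delta)\le\Delta'$. So it is nonnegative at $\delta=d$.

Let $r>r_2$ and $n=\nu-y\beta$, so that $n\ge1-y>0$. Then
\[
R=K^2(1-y),\qquad dR'=2K^2n,\qquad d^2R''=2K^2\big(\nu^2+2(\nu-1)-y\gamma\big).
\]
The claim, $2R(\Delta'R'+\Delta R'')\le3\Delta R'^2$, becomes
\[
(1-y)\big(2\beta n+\nu^2+2(\nu-1)-y\gamma\big)\le3n^2 .
\]
Since $-y\gamma\le -2y\beta+y+2(1-\beta)$, this is a consequence of
\begin{align*}
n^2-(1-y)(\nu^2-2y\beta+y)&=y(\nu-1)(\nu+1-2\beta)+y^2(1-\beta)^2\ge0,\\
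2n^2-2(1-y)\beta n=2n(\nu-\beta)&\ge2(1-y)\big((\nu-1)+(1-\beta)\big).
\end{align*}

\step{Step 3: Conclusion.} At $r_+$ we have $v=O(\Delta)$ and $R/R_x=O(\Delta^{-1})$. At infinity we have $v=O(1)$ and $R/R_x=O(r^{-1})$. Since $\Re\bar\psi P=\Re\bar\psi v$, it follows that $Q\to0$ at both ends. By \eqref{sonin}, $\Re\bar\psi P\ge0$ at $r_1$ and $\Re\bar\psi P\le0$ at $r_2$. Between these radii $R<0$, so $(\Re\bar\psi P)_x=|P|^2-R|\psi|^2$ is positive unless $\psi=0$.
\end{proof}

\subsection{Generalising the vector-field method}
Regard
\begin{equation}\label{xi}
\xi=(\omega,m,\lambda)=(iT,-i\Phi,-\cO)
\end{equation}
as a triple of commuting operators. Let $F[\psi]=F(\psi,\psi)$ be a sesquilinear differential expression, antilinear in its first argument. For a polynomial $p=\sum p_{\alpha\beta}\bar\xi^\alpha\xi^\beta$, define
\[
(pF)[\psi]=\sum p_{\alpha\beta}\,F(\xi^\alpha\psi,\xi^\beta\psi).
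\]
For example, $|\omega|^2|\psi|^2$ means $|T\psi|^2$, and $2\Im\omega\,|\psi|^2$ means $T|\psi|^2$. If the coefficients of $p$ depend only on $r$, then $\dv(pJ)=p\dv J+(\partial_rp)J^r$. The double-indexed currents of \cite{AB} are of this form, and a similar calculus is used in control theory \cite{WT}.

We treat $\xi$ and $\bar\xi$ as \emph{complex} variables. A theorem of Quillen \cite{Qu} turns strict positivity at all complex frequencies into a sum of squares of differential operators, and hence into an inequality at each point of spacetime. No analyticity in $\xi$ is required of the coefficients. Currents that work near different complex frequencies can therefore be added using an approximate partition of unity.

\subsection{Strategy of proof}
There are three problems to overcome.
\begin{enumerate}
\item \emph{No positive, conserved energy.} For each ratio $m/\omega$ there is a timelike vector field whose energy is monotone along the null geodesics with that ratio. The ergoregion causes no loss, because this field can change its direction freely in the forbidden region.
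\item \emph{Trapping.} Approximation errors must vanish wherever the Morawetz density degenerates. We multiply every part of the current that is not adapted to $\tau$ by the square of a function measuring the distance to the trapped set.
\item \emph{Lower-order terms.} At bounded frequency these have no sign. Carter's operator expresses $\partial_r^2\psi$ through symmetry operators, and this supplies radial currents that act as Hardy inequalities. They suffice if \eqref{ode} has no modes.
\end{enumerate}
In contrast to \cite{AB}, the hidden symmetry is thus used for the lower-order terms and not for trapping. Section \ref{S:prelim} sets up the currents and the positivity lemma. Section \ref{S:main} constructs a current for each complex frequency and combines them.

\section{Notation and preliminaries}\label{S:prelim}

From now on, $g$ is a fixed admissible metric. The \emph{density} of a current $J$ is $J^{t_*}$, and its \emph{horizon flux} is $-J^r|_{r=r_+}$. Its \emph{bulk} is $-\dv J$, with the \emph{source terms}, which contain a factor $\Sigma\Box\psi$ or its conjugate, removed. We write $|\nabla\psi|^2=|\partial_\theta\psi|^2+|\Phi\psi/\sin\theta+a\sin\theta\,T\psi|^2$ for the quadratic form of $\cO$, and $\nabla\psi$ for the associated vector, so that $\cO\psi=\dv\nabla\psi$.

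\subsection{Classical currents}
For a real vector field $X$, let
\[
\cJ^X[\psi]=-\Re\big(\overline{X\psi}\;G\,d\psi\big)+\tfrac12G(d\psi,d\bar\psi)\,X .
\]
A \emph{classical current} with vector field $X$ and function $w$ is
\begin{equation}\label{classical}
\cJ^X-\big(w+\tfrac12\dv X\big)\Re(\bar\psi\,G\,d\psi)+\Re(\bar\psi\,B\,d\psi)+|\psi|^2Z,
\end{equation}
where $B$ is a real, antisymmetric tensor and $Z$ is a real vector field. All coefficients are stationary. The bulk is a Hermitian form in $(\psi,d\psi)$, and its part quadratic in $d\psi$ is
\[
\fm_X+wG,\qquad \fm_X=-\tfrac12\mathcal L_XG .
\]
The horizon flux involves only $\psi$ and derivatives tangent to the horizon. If $X$ is future timelike, the dominant energy condition shows that the part of the density quadratic in $d\psi$ is positive definite. The same holds for the horizon flux, in the tangential derivatives.

Let $X=y\,\partial_r+X_0(r)$ in Boyer--Lindquist coordinates, where $y=y(r)$ and $X_0$ is a combination of $T$ and $\Phi$. Then
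\begin{equation}\label{m1}
\fm_X(\eta,\eta)=\big(\Delta y'-\tfrac12y\Delta'\big)\eta_r^2+\tfrac12y\,(k^2)'+\Delta\eta_r\,X_0'\cdot\eta .
\end{equation}
If $X_0=B=Z=0$ and $w=w(r)$, the only further term in the bulk is
\begin{equation}\label{lower}
\Delta\,(w+\tfrac12y')'\,\Re(\bar\psi\,\partial_r\psi).
\end{equation}

We shall choose $w$ by Finsler's lemma \cite{Fi}. It states that, if a real quadratic form $\fm$ is positive on the nonzero null vectors of a real quadratic form $G$, then $\fm+wG$ is positive definite for some $w\in\R$. Suppose that we work on subspaces of the cotangent spaces which form a closed subset of $T^*\mathcal M$. The condition on $w$ is then convex, and open in the base point. So $w$ can be chosen smooth, and equal to a given valid choice on a given closed region.

\subsection{The current near infinity}
Here we use a variant of the $r^p$ currents of \cite{DR2}. For large $r$, set
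\[
u=\sigma\psi,\quad \partial_*=\frac{\Delta}{\sigma^2}\partial_r,\quad L=\frac{\cK}{\sigma^2}+\partial_*,\quad \Lb=\frac{\cK}{\sigma^2}-\partial_*,\quad \Gamma=\frac{\Delta}{\sigma^4},\quad \hb=1+r^{-1/2}.
\]
A \emph{weight} is a smooth function $h$ on $[R_0,\infty)$ with $4\le h\le r$ and $r^{-1/2}h\le rh'\le h$. The function $h=r$ is a weight, and for every $R$ there is a bounded weight equal to $r$ on $[R_0,R]$. Define
\begin{align*}
J_h=\frac{\sigma^2}{\Delta}\Big[&h|Lu|^2\Lb+\hb|\Lb u|^2L+\Gamma|\nabla u|^2(hL+\hb\Lb)\\
&-2\Gamma\Re\big((hL\bar u+\hb\Lb\bar u)\nabla u\big)+\tfrac14hr^{-5/2}|u|^2L\Big].
\end{align*}
Apart from its last term, this is $\sigma^{-2}\cJ^{X_h}[u]$ for the timelike field $X_h=2(hL+\hb\Lb)$. Expanding $u=\sigma\psi$ shows that $J_h$ is a classical current with vector field $X_h$.

\begin{lemma}\label{L:far}
If $R_0$ is large, then for every weight $h$ and all $r\ge R_0$, the density of $J_h$ is equivalent to $h|Lu|^2+|\Lb u|^2+hr^{-2}|\nabla u|^2+hr^{-5/2}|u|^2$, and its bulk is at least
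\[
c\big(h'|Lu|^2+r^{-3/2}|\Lb u|^2+hr^{-3}|\nabla u|^2+hr^{-7/2}|u|^2\big).
\]
\end{lemma}
\begin{proof}
The statement on the density follows from $dt(L)=dt(\Lb)=1$, $|dt(\nabla u)|\le|a||\nabla u|$ and $\Gamma\sim r^{-2}$.

We have $\Delta\sigma^{-3}\Sigma\Box\psi=\partial_*^2u-\sigma^{-4}\cK^2u+\Gamma\cO u-Vu$, with $V=\sigma^{-1}\partial_*^2\sigma=O(r^{-3})$. Also $[L,\Lb]=O(r^{-3})\Phi$. Up to source terms, therefore, both $L\Lb u$ and $\Lb Lu$ equal $\Gamma\cO u+O(r^{-3})(|u|+|\Phi u|)$. The fields $\sigma^2L/\Delta$ and $\sigma^2\Lb/\Delta$ are divergence free, and $L$ and $\Lb$ commute with $\partial_\theta$ and $\Phi/\sin\theta+a\sin\theta\,T$. Thus $\Delta/\sigma^2$ times the bulk equals
\begin{align*}
&(\partial_*h)|Lu|^2-(\partial_*\hb)|\Lb u|^2-\partial_*\big((h-\hb)\Gamma\big)|\nabla u|^2-\tfrac14L\big(hr^{-5/2}|u|^2\big)\\
&\qquad+O(r^{-3})\big(h|Lu|+|\Lb u|\big)\big(|u|+|\Phi u|\big).
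\end{align*}
The coefficient of $|\nabla u|^2$ is at least $hr^{-3}/4$. Up to relative errors $O(r^{-1})$ in the coefficients, the fourth term is at least
\[
\tfrac38hr^{-7/2}|u|^2-\tfrac12hr^{-5/2}|u||Lu|\ge\tfrac18hr^{-7/2}|u|^2-\tfrac14h'|Lu|^2 .
\]
Since $|\Phi u|\lesssim|\nabla u|+|Lu|+|\Lb u|$ and $hr^{-3/2}\le h'$, $h\le r$, the second line is absorbed when $R_0$ is large.
\end{proof}

A current is \emph{standard} on $r\geq R$ if it equals $J_h+c'\cJ^T$ there, for a bounded weight $h$ and a constant $c'>0$. The bulk of $\cJ^T$ vanishes. For large $R$, a standard current therefore has density equivalent to $e_0[\psi]$, bulk at least $c\,b_0[\psi]$, and source terms bounded by $Cr^{-1}e_0[\psi]^{1/2}|\Sigma\Box\psi|$.

\subsection{Symmetry-valued coefficients}
Write
\[
\zeta=(\omega,m),\qquad \jz^2=1+|\omega|^2+|m|^2,\qquad \jl^2=1+|\lambda|^2,\qquad W=\jz^2\jl^2 .
\]
We compactify the space of complex frequencies to $\fX=\C P^2\times\C P^1$, with homogeneous coordinates $z=[1:\omega:m]$ and $z'=[1:\lambda]$. A \emph{regular function} is a quotient $p/W^n$, where $p$ is a polynomial of degree at most $n$ in each of $\zeta,\bar\zeta,\lambda,\bar\lambda$, whose coefficients are smooth, stationary functions on $\mathcal M$. Regular functions extend continuously to $\fX$. By the Stone--Weierstrass theorem, those with constant coefficients are dense in $C(\fX)$.

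Quadratic expressions with regular coefficients are formal fractions. Identities between them hold after multiplication by a power of $W$. We write $F\succeq0$ if, for all large $N$, $(W^NF)[\psi]\ge0$ at each point and for every smooth $\psi$. This relation is preserved by sums, by nonnegative functions on $\mathcal M$, and by factors $|p(\xi)|^2/\jz^{2n}$ with $p$ a holomorphic polynomial.

A \emph{first-order form} is a Hermitian form in $(\psi,d\psi)$ with regular coefficients. For $x\in\mathcal M$ and $\xi=(z,z')\in\fX$, let $E_{x,\xi}$ be the space of values $(\psi,d\psi)$ at $x$ for which
\[
(\psi,\,iT\psi,\,-i\Phi\psi)\in\C z .
\]
In particular, $\psi=0$ on $E_{x,\xi}$ if $z$ lies on the line at infinity. A first-order form is \emph{positive at $\xi$} if it is positive definite on $E_{x,\xi}$ at the points $x$ under consideration. For horizon fluxes, this refers to $\psi$ and its tangential derivatives only. On compact sets of $x$, positivity is an open condition in $\xi$. The substitutions $T\psi=-i\omega\psi$ and $\Phi\psi=im\psi$ are identities in our calculus, and they do not change the values of a form on $E_{x,\xi}$.

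\subsection{The positivity lemma}
The following is a version with parameters of the theorem of Quillen \cite{Qu} and Catlin and D'Angelo \cite{CD}. The proof adapts the argument of Reznick \cite{Re}.

\begin{lemma}\label{L:pos}
Let $x$ range over a bounded interval of $r$, endpoints included.
\begin{enumerate}
\item[(i)] Let $f$ be a regular Hermitian matrix which is positive definite for all $x$ and all $\xi\in\fX$. If $\mathbf v[\psi]$ is a column of linear differential expressions, then $\mathbf v^*f\mathbf v\succeq0$. If $f$ is scalar and $F\succeq0$, then $fF\succeq0$.
\item[(ii)] If a first-order form $F$ is positive at every $\xi\in\fX$, then $c\,e_0\preceq F\preceq C\,e_0$. A horizon flux that is positive at every $\xi$ is $\succeq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use unit representatives for points of $\fX$, and define
\[
(\mathcal B_Nf)(z,z')=c_N\int_\fX f(s,s')\,|\langle z,s\rangle|^{2N}|\langle z',s'\rangle|^{2N}\,ds\,ds',
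\]
with the invariant measure and $\mathcal B_N1=1$. As $N\to\infty$, $\mathcal B_Nf\to f$ uniformly for continuous $f$. The operator $\mathcal B_N$ commutes with $U(3)\times U(2)$, and $L^2(\fX)$ is multiplicity free. Hence $\mathcal B_N$ preserves the finite-dimensional, invariant space of functions $p/W^n$. On this space it is invertible for large $N$, and its inverse tends to the identity. Thus $f=\mathcal B_Nf_N$, where $f_N$ is positive definite for large $N$, uniformly in $x$. This gives the polynomial identity
\[
W^Nf=c_N\int_\fX f_N(s,s')\,|S_{s,s'}(\xi)|^2\,ds\,ds',
\]
where $S_{s,s'}=(\bar s_0+\bar s_1\omega+\bar s_2m)^N(\bar s'_0+\bar s'_1\lambda)^N$. Consequently $(W^N\mathbf v^*f\mathbf v)[\psi]$ is an integral of the nonnegative quantities $\mathbf v[S_{s,s'}\psi]^*f_N\,\mathbf v[S_{s,s'}\psi]$. The scalar statement follows in the same way.

For (ii), let $\Pi=|z\wedge(\psi,iT\psi,-i\Phi\psi)|^2/|z|^2$. As a quadratic expression, $\Pi$ is zero, because $T$ and $\Phi$ commute. As a matrix, it is nonnegative with kernel $E_{x,\xi}$. By compactness, $F+\Lambda\Pi-c\,e_0$ is a positive-definite matrix for large $\Lambda$ and small $c$, as is $Ce_0-F$ for large $C$. Now apply (i). Horizon fluxes are treated in the same way.
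\end{proof}

\section{The monotone-energy argument}\label{S:main}

\subsection{Set-up for the degenerate bulk}
From now on, $K$ and $\tau$ are also regarded as polynomials in the complex variable $\zeta$. Define the regular functions
\[
\fd_1=\chi\,\frac{1+|\tau|^2}{\jz^2},\qquad \fd_2=1-\chi,\qquad \fd=\fd_1+\fd_2 .
\]
Near the horizon and for large $r$, we have $\fd=1$. The function $\fd$ vanishes only if $z$ lies at infinity, $\chi=1$ and $\tau=0$. The coefficient of $m$ in $\tau$ is $a\Delta'\ne0$, so this forces $z=[0:\omega:m]$ with $(\omega,m)$ real. For fixed $\xi_0\in\fX$, let $\fd_0(r)=\fd(r,\xi_0)$. By lemma \ref{L:geo}, $\fd_0$ has at most one zero.

We consider currents whose components and bulk are first-order forms, and whose horizon flux is tangential. Their source terms are products of $(\psi,d\psi)$ and $\Sigma\Box\psi$ with regular coefficients, and they are standard for large $r$.

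\begin{definition}\label{D:adapted}
Such a current is \emph{adapted to $\xi_0$} if its density and horizon flux are positive at $\xi_0$, and its bulk can be written as
\begin{equation}\label{normal}
\fd_1F_1+\fd_2F_2+A .
\end{equation}
Here $F_1,F_2$ must be first-order forms that are positive at $\xi_0$, and $A$ must be a Hermitian form in $(\psi,\partial_r\psi)$ with regular coefficients that is positive definite at $\xi_0$.
\end{definition}

By a partition of unity in $r$, it is enough to find such a representation near each radius.

\begin{lemma}\label{L:divide}
\begin{enumerate}
\item[(i)] Suppose that a first-order form $F$ has the form \eqref{normal}, with no sign conditions. If $F$ is positive at $\xi_0$ at a radius where $\fd_0>0$, then it has a representation as in definition \ref{D:adapted} near that radius.
\item[(ii)] Suppose that $J'$ vanishes near any zero of $\fd_0$. Then the bulk of $(\fd/\fd_0)^2J'$ is $\fd$ times a first-order form. At $\xi_0$, its components and bulk agree with those of $J'$.
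\end{enumerate}
\end{lemma}
\begin{proof}
For (i), write $F=\fd\,(F/\fd_0)+(1-\fd/\fd_0)F$, and use the given representation in the second term. Its coefficients then vanish at $\xi_0$. Finally, move a small multiple of $\fd\,(|\psi|^2+|\partial_r\psi|^2)$ from the first term into $A$. For (ii), let $F'$ be the bulk of $J'$. The new bulk is $(\fd/\fd_0)^2F'-2(\fd/\fd_0)\,\partial_r(\fd/\fd_0)J'^r$, and $\fd/\fd_0=1$ at $\xi_0$.
\end{proof}

When $\fd_0>0$ everywhere, it therefore suffices to find a current whose density, horizon flux and bulk are all positive at $\xi_0$.

We need two auxiliary currents. For a weight $h$, choose a stationary, future timelike field $X_b$ equal to $X_h+T$ for large $r$. The only null covectors with $\eta_t=\eta_\phi=0$ are the multiples of $dr$ on the horizon. On these, $\fm_{X_b}=-\frac12X_b^r\Delta'\eta_r^2>0$. By Finsler's lemma there is a classical current $J_b$, with vector field $X_b$ and equal to $J_h+\cJ^T$ for large $r$, such that
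\begin{equation}\label{base}
\text{the bulk of $J_b$ is positive definite on }\{\psi=T\psi=\Phi\psi=0\}.
\end{equation}
The second current is
\begin{equation}\label{null}
J_{\mathrm n}=\Im(\bar\psi\,\Phi\psi)\,T-\Im(\bar\psi\,T\psi)\,\Phi,\qquad -\dv J_{\mathrm n}=2\Im(\bar\omega m)|\psi|^2 .
\end{equation}
It has no radial component, and it vanishes when $\psi=0$.

\subsection{Choosing the vector fields}\label{SS:fields}

\begin{lemma}\label{L:field}
Let $(\omega,m)$ be a real unit vector and $h$ a bounded weight. There is a stationary, future timelike field $X$, equal to $X_h+c'T$ for large $r$ with $c'>0$, such that $\fm_X>0$ on all nonzero null covectors with $(\eta_t,\eta_\phi)\in\R(-\omega,m)$, except at the zero $r_c\in(r_+,\infty)$ of $\tau$, if there is one. Near that zero,
\[
X=\varepsilon K\tau\,\partial_r+Z_0,
\]
where $\varepsilon>0$ and $Z_0$ is a constant combination of $T$ and $\Phi$.
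\end{lemma}
\begin{proof}
\step{Step 1: The horizon.} We use the red-shift effect \cite{DR1}. In ingoing Eddington--Finkelstein coordinates, $G(\eta,\eta)=\Delta\eta_r^2+2\eta_r\,\cK\cdot\eta+\cO(\eta)$. In these coordinates let
\[
X_H=-\big(1+\Lambda(r-r_+)\big)\partial_r+\Lambda(r-r_+)\cK .
\]
On null covectors at $r=r_+$,
\[
\fm_{X_H}=\Lambda\big((\cK\cdot\eta)^2+\tfrac12\cO(\eta)\big)+\tfrac12\Delta'\eta_r^2+2r\eta_r\eta_t .
\]
By \eqref{Kth}, $\eta_t^2\lesssim(\cK\cdot\eta)^2+\cO(\eta)$. For large $\Lambda$, therefore, $\fm_{X_H}>0$ on all nonzero null covectors in a collar of the horizon. By lemma \ref{L:far}, the same holds for $X_h$ at large $r$.

\step{Step 2: Monotonicity.} For $r>r_+$ we may normalise $(\eta_t,\eta_\phi)=(-\omega,m)$. In Boyer--Lindquist coordinates put $p=\Delta\eta_r$ and $Y=y|K|/\Delta$. Formula \eqref{m1} becomes
\begin{equation}\label{m2}
\fm_X=\frac{Y'}{|K|}\,p^2+\frac12\,y\,(k^2)'\Big(1-\frac{p^2}{K^2}\Big)+p\,X_0'\cdot\eta .
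\end{equation}
On null covectors, $K\neq0$ and $p^2\le K^2$. The null cone is invariant under $p\mapsto-p$. Hence positivity of $\fm_X$ on it is preserved if $X_0'$ is multiplied by a function with values in $[0,1]$.

We construct a field $X_1=y\partial_r+X_0$ which equals $X_h$ for large $r$, and which equals $X_H$ plus a constant combination of $T$ and $\Phi$ near $r_+$. First cut off $X_0'$, both in a thin collar and at large $r$, so that it vanishes in between. Next consider $y$. If $K(r_+)\ne0$, the function $Y$ belonging to $X_H$ is negative with $Y'>0$ near $r_+$. If $\omega\ne0$, the function $Y=2(h-\hb)|K|/\sigma^2$ belonging to $X_h$ is positive with $Y'>0$ for large $r$. By lemma \ref{L:geo}(i), we can extend these pieces to a function with $Y'>0$ that has the sign of $(k^2)'$. If $r_c$ is a zero of $\tau$, we can take $y=\varepsilon K\tau$ near it, with $\varepsilon$ small. In all other cases, the radii near $r_c\in[r_+,\infty]$ are forbidden, by lemma \ref{L:geo}(ii). There we modify $y$ freely, so that it is smooth and has the required form at the ends. By \eqref{m2}, $\fm_{X_1}$ has the stated positivity.

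\step{Step 3: The timelike property.} The field $\cK$ is future timelike for $r>r_+$ and is normal to the horizon. Let $X_2=\alpha(r)\cK$, where $\alpha$ is smooth and positive on $[r_+,\infty)$ and equals $1/|K|$ near the closure of the allowed radii. If $r_c$ is a zero of $\tau$, we also take $\alpha=1/|K|$ near it, and replace $X_2$ by the Killing field $\cK(r_c)/|K(r_c)|$ on a smaller neighbourhood. For large $r$, replace $X_2$ by $T/|\omega|$, or by $T$ if $\omega=0$. Make both replacements through convex combinations.

The result is timelike for $r>r_+$, and $X_2\cdot\eta$ is locally constant in $r$ near the allowed radii. So $\fm_{X_2}=0$ on all null covectors under consideration. This includes those on the horizon: if $K(r_+)=0$, they are multiples of $dr$. At the horizon, $g(X_1,\cK)=\Sigma X_1^r<0$. Hence $X=X_1+\Lambda X_2$ is future timelike on all of $\mathcal M$ for large $\Lambda$.
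\end{proof}

\subsection{Infinite frequencies}

\begin{proposition}\label{P:high}
If $\xi_0=([0:\omega_0:m_0],z')$, there is a current adapted to $\xi_0$.
\end{proposition}
\begin{proof}
Recall that $\psi=0$ on $E_{x,\xi_0}$. Thus the density and horizon flux of any classical current with a timelike vector field are positive at $\xi_0$.

\step{Step 1: Nonreal directions.} Let $I=\Im(\bar\omega m)$, and suppose that $\Im(\bar\omega_0m_0)\ne0$. Add $\Lambda\kappa(r)I\jz^{-2}J_{\mathrm n}$ to $J_b$, where $h$ is bounded and the cutoff $\kappa\geq0$ equals $1$ wherever $J_b$ is not standard. By \eqref{null}, this adds
\[
2\Lambda\kappa\,\frac{I^2}{\jz^4}\big(|\psi|^2+|T\psi|^2+|\Phi\psi|^2\big)
\]
to the bulk. By \eqref{base}, the bulk is positive at $\xi_0$ for large $\Lambda$. Since $\fd_0>0$, lemma \ref{L:divide} applies.

\step{Step 2: Real directions with $\fd_0>0$.} Take $X$ from lemma \ref{L:field}. Any zero of $\tau$ has $\chi<1$, and so is forbidden. Thus $\fm_X>0$ on all nonzero null covectors with the given ratio. Finsler's lemma gives a classical current, standard for large $r$, whose bulk is positive at $\xi_0$. Apply lemma \ref{L:divide} again.

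\step{Step 3: A model near the trapped radius.} Now let $\fd_0(r_c)=0$, and take $\varepsilon$ and $Z_0$ from lemma \ref{L:field}. Let $\kappa\ge0$ be a cutoff supported in $\{\chi>0\}$ and equal to $1$ near $r_c$. Define the real, regular functions
\[
y=\varepsilon\kappa\,\frac{\Re(\bar K\tau)}{\jz^2},\qquad w=\delta\kappa\,\fd .
\]
Consider the current \eqref{classical} with vector field $y\partial_r+Z_0$, function $w$, $B=0$ and $Z=-\Lambda y\partial_r$. It is linear in $y$ and $w$, so it makes sense with these coefficients. The second term of \eqref{m1} contributes
\[
\frac{\varepsilon\kappa}{2\Delta^2\jz^2}\,(\Re\bar K\tau)^2|\psi|^2
\]
to its bulk. We have $\Im(\bar K\tau)=4ar\Delta I$. By adding a regular multiple of $\kappa J_{\mathrm n}$, we can therefore replace $(\Re\bar K\tau)^2$ by $|K|^2|\tau|^2$. Call the resulting current $J_0$. By \eqref{m1} and \eqref{lower}, its bulk has the form \eqref{normal} everywhere, with
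\begin{align*}
F_1&=\frac{\varepsilon\kappa}{2\chi\Delta^2}|\cK\psi|^2+\delta\kappa\,G(d\psi,d\bar\psi),\qquad F_2=\delta\kappa\,G(d\psi,d\bar\psi),\\
A&=\big(\Delta y'-\tfrac12y\Delta'\big)|\partial_r\psi|^2+\big(\Delta(w+\tfrac12y')'+2\Lambda y\big)\Re(\bar\psi\,\partial_r\psi)\\
&\qquad+\Big(\Lambda y'-\frac{\varepsilon\kappa|K|^2}{2\Delta^2\jz^2}\Big)|\psi|^2 .
\end{align*}

We check positivity at $(r_c,\xi_0)$. Since $G(d\psi,d\bar\psi)=\Delta|\partial_r\psi|^2-|\cK\psi|^2/\Delta+|\nabla\psi|^2$, the form $F_1$ is positive for small $\delta>0$. If $r_c$ is forbidden, then $G$ has no null vectors in $E_{x,\xi_0}$, so $F_2$ is positive. If $r_c$ is allowed, then $\fd_2=0$ near $r_c$, and we may replace $F_2$ by $e_0$ there. Finally, $y=0$ and $y'>0$ at $(r_c,\xi_0)$ by lemma \ref{L:geo}. So $A$ is positive definite for large $\Lambda$. These statements persist for $r$ near $r_c$.

\step{Step 4: Extending the model.} At $\xi_0$ and near $r_c$, the vector field of $J_0$ is the field $X$ of lemma \ref{L:field}. Let $w_0=\delta\kappa\fd_0$. By step 3, $\fm_X+w_0G$ is positive on $E_{x,\xi_0}$ for $r\ne r_c$ near $r_c$. By Finsler's lemma, there is a function $w_1$ for which $\fm_X+w_1G$ is positive on $E_{x,\xi_0}$ for all $r\ne r_c$. We can take it equal to $w_0$ near $r_c$, and equal to the function of the standard current for large $r$.

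Let $J'$ be a classical current with vector field $X-y(r,\xi_0)\partial_r-Z_0$ and function $w_1-w_0$. Choose its lower-order terms so that $J'$ vanishes near $r_c$ and $J'+\cJ^{Z_0}$ is standard for large $r$. Put
\[
J=J_0+(\fd/\fd_0)^2J' .
\]
By lemma \ref{L:divide}(ii), the bulk of $J$ has the form \eqref{normal}. On $E_{x,\xi_0}$, the density and horizon flux of $J$ are those of $\cJ^X$, and its bulk is $\fm_X+w_1G$. The required representation is given by step 3 near $r_c$, and by lemma \ref{L:divide}(i) elsewhere.
\end{proof}

\subsection{Absence of modes}
For real $m$, define the closed, convex set
\[
\cN(\omega,m)=\{\ell-2am\omega+a^2\omega^2s:\ 0\le s\le1,\ \ell\ge0,\ \ell s\ge m^2\}.
\]
For a solution $\psi$ of \eqref{ode}, let $\psi_*=e^{i\omega f_1-imf_2}\psi$ be the corresponding radial function in the regular coordinates. Let $u=\sigma\psi$ and $Lu=\partial_*u-iKu/\sigma^2$.

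\begin{proposition}\label{P:modes}
Let $m\in\R$, $\Im\omega\ge0$ and $\lambda\in\cN(\omega,m)$. Every nonzero solution of \eqref{ode} satisfies
\[
\int_{r_+}^{r_++1}|\psi_*'|^2\,dr+\int_{R_0}^\infty|Lu|^2\,dr=\infty .
\]
\end{proposition}
\begin{proof}
Fix $\ell$ and $s$, and regard $\lambda$ as a function of $(\omega,m)$.

\step{Step 1: The ends.} The function $\tilde\psi=e^{i\int K/\Delta}\psi$ differs from $\psi_*$ by a smooth, nonvanishing factor near $r_+$. It satisfies
\[
(\Delta e^{-\Theta}\tilde\psi')'=e^{-\Theta}(\lambda+iK')\tilde\psi,\qquad \Theta'=2iK/\Delta .
\]
Since $\Re\Theta'\le0$, integration from $r_+$ gives a Volterra equation with bounded kernel. This yields a solution $\psi_H$ with $\tilde\psi_H\in C^1$ and $\tilde\psi_H(r_+)=1$. The Wronskian of two independent solutions $\tilde\psi$ is a nonzero multiple of $e^\Theta/\Delta$, which is not in $L^2$ near $r_+$. So the first integral is finite only for multiples of $\psi_H$.

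Let $x$ now denote a tortoise coordinate, $\partial_x=\partial_*$. Then
\[
u_{xx}+(\omega^2-\mathcal V)u=0,\qquad \mathcal V=(\ell+a^2\omega^2s)\,x^{-2}+O(x^{-5/2}),
\]
locally uniformly in the parameters. For $\omega\ne0$, standard asymptotic theory gives solutions $u_\pm\sim e^{\pm i\omega x}$, with the corresponding asymptotics for their derivatives. The Jost solution is $u_+=e^{i\omega x}v$, with $v-1$ and $v_x$ both $O(x^{-1})$. The second integral is finite only for multiples of $u_+$.

For $\omega\neq0$, we must therefore show that the Wronskian $\mathcal W(\omega,m)$ of $\sigma\psi_H$ and $u_+$ does not vanish. It is continuous on $\{\Im\omega\ge0,\ \omega\ne0\}$, jointly in $m$, and holomorphic for $\Im\omega>0$.

\step{Step 2: Real $\omega\ne0$.} The flux $j=\Im(\bar\psi\Delta\psi')=\Im(\bar uu_x)$ is constant. If $\mathcal W=0$, then for $\psi_H$ it equals both $-K(r_+)$ and a positive multiple of $\omega$. Hence $\omega K(r_+)<0$. This implies $|a\omega|<|m|$, so that $s>0$ and $\lambda\ge(m-a\omega s)^2/s>0$. Lemma \ref{L:barrier} gives a contradiction.

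\step{Step 3: $\omega=0$.} If either $Lu$ or $u_x$ is in $L^2$ near infinity, then $|u|\lesssim x^{1/2}$, and both are in $L^2$. We show that this is impossible for $u=\sigma\psi_H$. If $m\ne0$, then $j=am\ne0$, so $|u_x|\gtrsim x^{-1/2}$. If $m=0$, then $(\Delta\psi_H')'=\ell\psi_H$, so $|\psi_H|$ is nondecreasing and $|u|\ge r$.

\step{Step 4: $\Im\omega>0$.} We deform $m$ linearly to $0$, which preserves $\ell s\ge m^2$; compare \cite{HW}. If $\mathcal W=0$, then $\psi_H$ decays exponentially in $x$ at both ends. Multiplying \eqref{ode} by $\bar\psi$ and integrating gives
\[
A_2\omega^2-2A_1m\omega+A_0m^2=\int\big(\Delta|\psi'|^2+\ell|\psi|^2\big)dr>0 .
\]
Here $A_1$ is real, and
\[
A_0=\int\frac{a^2}{\Delta}|\psi|^2dr,\qquad A_2=\int\Big(\frac{\sigma^4}{\Delta}-a^2s\Big)|\psi|^2dr\ge\int\frac{r^4}{\Delta}|\psi|^2dr .
\]
A nonreal root of this quadratic has $|\omega|^2<A_0m^2/A_2\le a^2m^2/r_+^4$. So the zeros of $\mathcal W$ are bounded, and there are none for $m=0$.

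By Hurwitz's theorem, the set of $m$ on the segment for which $\mathcal W$ has a zero with $\Im\omega>0$ is open. We show that it is also closed, and hence empty. By step 2, it suffices to exclude a sequence of zeros $\omega_n\to0$.

For such a sequence let $v=e^{-i\omega_nx}\sigma\psi_H$, which satisfies $v_{xx}+2i\omega_nv_x=\mathcal Vv$. Fix $x_0$ so large that $\mathcal V_1=\mathcal V-\ell x^{-2}$ obeys $|\mathcal V_1|\le x^{-2}/8$ for $x\ge x_0$ and large $n$. Then
\begin{align*}
\Big(x|v_x|^2-\frac{\ell}{x}|v|^2\Big)_x&=(1+4x\Im\omega_n)|v_x|^2+\frac{\ell}{x^2}|v|^2+2x\Re(\mathcal V_1v\bar v_x)\\
&\ge|v_x|^2-\frac{|v||v_x|}{4x}.
\end{align*}
Integrate over $(x_0,\infty)$. The boundary term at infinity vanishes. Hardy's inequality, $\|v/x\|_{L^2}\le2\|v_x\|_{L^2}+C|v(x_0)|$, then gives
\[
\|v_x\|_{L^2(x_0,\infty)}\le C\big(|v(x_0)|+|v_x(x_0)|\big).
\]
Along a subsequence, $v$ converges locally in $C^1$ to the solution $\sigma\psi_H$ with $\omega=0$. This solution then has $u_x\in L^2$, which contradicts step 3.
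\end{proof}

\subsection{Finite frequencies}

\begin{proposition}\label{P:low}
If $\xi_0=(\omega_0,m_0,\lambda_0)$ with $\zeta_0=(\omega_0,m_0)\in\C^2$ and $\lambda_0\in\C P^1$, there is a current adapted to $\xi_0$.
\end{proposition}
\begin{proof}
Here $\fd_0>0$, so it suffices to make the density, horizon flux and bulk positive at $\xi_0$.

\step{Step 1: Reduction to a compactly supported error.} Start from $J_b$ with the weight $h=r$. On the subspace of $E_{x,\xi_0}$ where $\psi=0$, we also have $T\psi=\Phi\psi=0$. By \eqref{base}, all three forms are positive there. Add $\Lambda\kappa_0|\psi|^2X_b$, where $\kappa_0(r)\ge0$ vanishes for large $r$ and equals $1$ wherever $J_b\ne J_h+\cJ^T$. For large $\Lambda$, the density and horizon flux become positive at $\xi_0$.

Next add $-\beta(r)|\psi|^2\partial_r$, where $\beta$ is supported near $r_+$ and $\beta(r_+)=0$. This changes neither the density nor the horizon flux, and at $r_+$ it adds $\beta'|\psi|^2$ to the bulk. For large $\beta'(r_+)$, the bulk is thus positive at $\xi_0$ near the horizon. Call the result $J_1$, and its bulk $F$. There is a nonnegative $\kappa\in C_c^\infty((r_+,\infty))$ such that
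\begin{equation}\label{error}
F+\kappa|\psi|^2\quad\text{is positive at }\xi_0 .
\end{equation}

In the remaining steps we remove $\kappa|\psi|^2$ by adding a current with compact support in $(r_+,\infty)$ and nonnegative density. After that, we replace $h$ by a bounded weight which equals $r$ on a neighbourhood of $[R_0,R]$, where $R$ lies beyond all the modifications. By lemma \ref{L:far}, this preserves positivity. Below, $\Lambda$ is a large constant.

\step{Step 2: $\Im m_0\neq0$ or $\Im\omega_0<0$.} Add $\Lambda(\Im m_0)\kappa|\psi|^2\Phi$ or $\Lambda\kappa|\psi|^2T$, respectively. At $\xi_0$, the bulk is $2\Lambda(\Im m_0)^2\kappa|\psi|^2$ or $-2\Lambda(\Im\omega_0)\kappa|\psi|^2$.

\step{Step 3: $m_0\in\R$ and $\lambda_0\notin\cN(\omega_0,m_0)$.} For a regular function $f(\xi)$, the current $-\kappa\Re(f\bar\psi\sn\psi)$ has no density. By the definition of $\cO$, its bulk is
\[
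\kappa\Re\Big(f\big(|\sn\psi|^2+(a^2\omega^2\sin^2\theta-2am\omega-\lambda)|\psi|^2\big)\Big).
\]
If $\lambda_0=\infty$, take $f=-\Lambda\bar\lambda\jl^{-2}\jz^{-4}$. The bulk at $\xi_0$ is then $\Lambda\langle\zeta_0\rangle^{-4}\kappa|\psi|^2$.

If $\lambda_0$ is finite, separate it from $\cN(\omega_0,m_0)$. This gives $f_0\in\C$ with $\Re f_0(\lambda'-\lambda_0)\ge1$ for all $\lambda'\in\cN(\omega_0,m_0)$, and necessarily $\Re f_0\ge0$. Take $f=\Lambda f_0\jl^{-2}\jz^{-4}$. On $E_{x,\xi_0}$ we have $\sin^2\theta\,|\sn\psi|^2\ge m_0^2|\psi|^2$. So if $\psi\neq0$, then
\[
|\sn\psi|^2/|\psi|^2-2am_0\omega_0+a^2\omega_0^2\sin^2\theta\in\cN(\omega_0,m_0).
\]
The bulk at $\xi_0$ is therefore at least $c\Lambda\kappa|\psi|^2$. In both cases it is a first-order form, because of the factors $\jl^{-2}\jz^{-4}$.

\step{Step 4: $m_0\in\R$, $\Im\omega_0\ge0$ and $\lambda_0\in\cN(\omega_0,m_0)$.} Let $U=(\psi,\partial_r\psi)$. By the definition \eqref{xi} of $\xi$, up to source terms,
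\[
\partial_rU=\mathcal A(r,\xi)U\qquad(r>r_+).
\]
Here $\mathcal A$ is a polynomial of degree at most two in $\zeta$ and one in $\lambda$. At $\xi_0$, this system is \eqref{ode}, written for $\psi_*$.

By \eqref{error} and lemma \ref{L:far} with $h=r$, there is a Hermitian form $H(r)$ in $U$, smooth in $r$ and independent of the angles, with these properties:
\begin{itemize}
\item $F-H$ is positive at $\xi_0$;
\item $H=\delta|U|^2$ near $r_+$, for some $\delta>0$;
\item $H=\delta(|Lu|^2+r^{-5/2}|u|^2)$ for large $r$, with $L$ evaluated at $\xi_0$.
\end{itemize}
Using a fundamental matrix of the system at $\xi_0$, regard $H(r)$ as a form $\tilde H(r)$ on the two-dimensional space of solutions. It is positive outside a compact interval. By proposition \ref{P:modes}, $\int\tilde H\,dr=+\infty$ on each nonzero solution. By monotone convergence and compactness of the unit sphere, there is $\kappa_1\in C_c^\infty((r_+,\infty))$, with $0\le\kappa_1\le1$ and equal to $1$ on that interval, such that
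\[
H_0=\int\kappa_1\tilde H\,dr\quad\text{is positive definite.}
\]
Take $\kappa_2\in C_c^\infty((r_+,\infty))$ with $\kappa_2\geq0$ and $\int\kappa_2\,dr=1$, and put
\[
\tilde f(r)=\int_{r_+}^r\big(\kappa_1\tilde H-\kappa_2H_0\big)\,dr' .
\]
Then $\tilde f$ has compact support in $(r_+,\infty)$, and $\tilde H-\tilde f'=(1-\kappa_1)\tilde H+\kappa_2H_0\ge0$. Let $f(r)$ be the form in $U$ that corresponds to $\tilde f$. Add to $J_1$ the current
\[
\frac{\langle\zeta_0\rangle^4\langle\lambda_0\rangle^2}{\jz^4\jl^2}\;(U^*fU)\,\partial_r .
\]
Its bulk is the same prefactor times $-U^*(f'+\mathcal A^*f+f\mathcal A)U$, which is a first-order form. At $\xi_0$ this corresponds to $-\tilde f'$. The total bulk at $\xi_0$ is thus $F-H$ plus a nonnegative form.
\end{proof}

\subsection{Closing the argument}

\begin{proof}[Proof of theorem \ref{T:main}]
By propositions \ref{P:high} and \ref{P:low}, each point of $\fX$ has an adapted current. That current is also adapted to all nearby points. Indeed, the conditions are open on a compact interval of $r$, and beyond it the current is standard. By compactness of $\fX$, we obtain currents $J_{(1)},\dots,J_{(n)}$ adapted to all points of open sets that cover $\fX$. Choose $R$ beyond the support of $\chi$ such that all of them are standard on $r\ge R$.

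Take a continuous partition of unity on $\fX$ subordinate to this cover. For $r\le R$, form the corresponding convex combinations of the densities, of the horizon fluxes, and of the forms $F_1,F_2,A$ in \eqref{normal}. These are positive at every $\xi\in\fX$. This remains true if the partition is replaced by sufficiently close, strictly positive, regular functions $p_1,\dots,p_n$ of $\xi$ alone. Put
\[
\hat J=\sum_{j=1}^n p_jJ_{(j)} .
\]
The $p_j$ commute with the divergence. For $r\le R$, lemma \ref{L:pos} therefore gives $c\,e_0\preceq\hat J^{t_*}\preceq C\,e_0$, a horizon flux $\succeq0$, and
\[
\text{bulk of }\hat J\ \succeq\ c\big(\fd\,e_0+|\psi|^2+|\partial_r\psi|^2\big).
\]
Since $\jz^{-2}\big(|\psi|^2+|T\psi|^2+|\Phi\psi|^2\big)=|\psi|^2$, we have $\fd_1e_0\succeq c\chi|\tau|^2|\psi|^2=c\chi|\mathcal T\psi|^2$. So the bulk is $\succeq c\,b_0$. For $r\ge R$, the same bounds follow from lemma \ref{L:far} and the scalar case of lemma \ref{L:pos}(i), applied to $p_j-c$ and $C-p_j$.

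Choose $N\ge2$ so large that multiplication by $W^N$ clears all denominators and makes each of these finitely many relations a pointwise inequality. Let $J=W^N\hat J$. The polynomial $W^N$ is a combination, with positive coefficients, of all the $|S(\xi)|^2$ with $S\in\mathbb S_N$. Hence $W^Ne_0$ and $W^Nb_0$ are equivalent to $e_N$ and $b_N$. The source terms become products of $S\psi$ or $dS\psi$ with $S'(\Sigma\Box\psi)$, where $S,S'\in\mathbb S_N$. They have the bound stated in (iii), by the remark after lemma \ref{L:far} when $r$ is large.
\end{proof}

\begin{proof}[Proof of corollary \ref{C:main}]
By finite speed of propagation, $\psi$ vanishes for large $r$ on $\{t_1\le t_*\le t_2\}$. Integrate (iii) over this region, and use (i) and (ii). For the last statement, note that $\sL=\cO-2aT\Phi-a^2\sin^2\theta\,T^2$. The Sobolev inequality on $S^2$ thus bounds $|\psi|^2$ by $C\sum_{S\in\mathbb S_2}\int_{S^2}|S\psi|^2$. Integrating inwards from infinity bounds this by $Cr^{-1}E(t_*)$, and $E(t_*)\le E(0)$.
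\end{proof}

\end{document}
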